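\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{thmE}{Theorem E}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Eh}{\widehat{E}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Out}{\mathrm{Out}}

\begin{document}

\title[Coprime actions with few fixed points]{Coprime actions with few fixed points on arbitrary finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

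\begin{abstract}
Let a finite group $A$ act coprimely on a finite group $G$, and let $\ell(A)$ be the length of a longest chain of subgroups of $A$. For solvable $A$ and $G$, Hartley and Isaacs bounded the index of the term $F_{2\ell(A)+1}(G)$ of the Fitting series in terms of $|A|$ and $|C_G(A)|$. Turull did the same for $F_{\ell(A)}(G)$ when $A$ acts with regular orbits. We prove, with no further hypothesis on $A$ or $G$, that $|G:F_{\ell(A)}(G)|\le|C_G(A)|^c$ for an explicit constant $c=c(A)$. The number $\ell(A)$ cannot be lowered for any $A\ne1$. The main tool is a large orbit theorem for towers of special groups whose centres may be fixed by $A$. In its proof, elements acting as field automorphisms are removed by means of auxiliary scalars, following an idea of Keller.
\end{abstract}

\maketitle

\section{Introduction}

A recurring theme in the theory of automorphisms of finite groups is that few fixed points force a large subgroup of small Fitting height. The model result is due to Fong \cite{Fo}, Hartley and Meixner \cite{HM} and Pettet \cite{Pe}: if $G$ has an automorphism of prime order $p$ with $m$ fixed points, then $|G:F(G)|$ is bounded in terms of $p$ and $m$.

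Now let an arbitrary group $A$ act coprimely on $G$. We write $\ell(A)$ for the length of a longest chain of subgroups of $A$, $F_i(G)$ for the terms of the Fitting series, and $h(G)$ for the Fitting height. For solvable $A$ and $G$, Hartley and Isaacs \cite{HI} showed that $|G:F_{2\ell(A)+1}(G)|$ is bounded in terms of $|A|$ and $|C_G(A)|$. Turull \cite{Tu90} replaced $2\ell(A)+1$ by $\ell(A)$, and proved that $h(G)\le\ell(A)+\ell(C_G(A))$, under the hypothesis that $A$ acts with regular orbits (see also the introduction of \cite{EG}). This hypothesis asks for regular orbits of subgroups of $A$ on irreducible sections of $G$, and it already fails for the dihedral group of order $8$ acting on $C_3\times C_3$. The problem left by these papers is whether $\ell(A)$ is the correct number in general. We show that it is, and that the index is polynomial in the number of fixed points.

\begin{thmA}
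Let a finite group $A$ act coprimely on a finite group $G$. Then
\[ |G:F_{\ell(A)}(G)|\le|C_G(A)|^{c},\qquad\text{where } c=3\,(2|A|)^{\ell(A)+2}. \]
\end{thmA}

For no $A\ne1$ can $\ell(A)$ be replaced by a smaller number, whatever function of $|A|$ and $|C_G(A)|$ is allowed on the right; see Section 10. Theorem A has the usual consequence for infinite groups.

\begin{corB}
Let a finite group $A$ act on a locally finite group $G$ whose elements have orders prime to $|A|$. If $C_G(A)$ is finite, then $G$ has a normal subgroup of index at most $|C_G(A)|^c$ whose finite subgroups are solvable of Fitting height at most $\ell(A)$.
\end{corB}

Turull's second inequality also holds without regular orbits, and it is witnessed by a single orbit of $A$.

\begin{thmC}
Let $A$ act coprimely on a finite solvable group $G$. Then there exists $x\in G$ such that
\[ h(G)\le\ell(A)-\ell(C_A(x))+\ell(C_G(A)). \]
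\end{thmC}

For solvable $A$, the difference $\ell(A)-\ell(C_A(x))$ is the number of prime factors of the length of the orbit of $x$, counted with multiplicity. When $C_G(A)=1$, Theorems A and C contain the inequality $h(G)\le\ell(A)$, which was studied by Berger \cite{Be}, Turull \cite{Tu86} and others and is recorded as a conjecture in \cite{GE}. The general problem does not reduce to that case by passing to a subgroup of bounded index, because a fixed point in the centre of a large extraspecial group lies in every such subgroup. We therefore need a result which allows $A$ to centralize the centres of the special groups involved. Reduced towers are defined in Section 3.

\begin{thmD}
Let $A$ act coprimely on $G$, and let $(R_1,\dots,R_h)$ be a reduced $A$-tower in $G$ with factors $P_1,\dots,P_h$. Let $f$ be the number of indices $i$ such that $A$ has no nontrivial fixed point on $P_i/\Phi(P_i)$. Then there exists $x\in R_h$ with $\ell(C_A(x))\le\ell(A)-f$. In particular, $f\le\ell(A)$.
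\end{thmD}

The chief factors on which $A$ does have fixed points are controlled by an explicit form of the fixed point theorem of Hartley and Isaacs \cite{HI}.

\begin{thmE}
Let $A$ act coprimely on a solvable group $G$, and let $V$ be an irreducible $\F_pGA$-module, where $p\nmid|A|$. If $C_V(A)\ne0$, then $\dim V\le(2|A|)^{\ell(A)+2}\dim C_V(A)$.
\end{thmE}

Let us explain how regular orbits are avoided. The idea comes from recent work of Keller \cite[Theorem D]{Ke} on orbits of $p$-groups on conjugacy classes. He observed that elements acting as field automorphisms can be ignored if one varies a vector by scalars, and that these scalars need not lie in the acting group. We use this twice. First, moving a vector by a diagonal group pushes its stabilizer into the stabilizer of any prescribed weight of the vector (Lemma \ref{move}). This removes field automorphisms and permutations of blocks together, and it proves Theorem D when the $P_i$ are abelian. Second, for nonabelian $P_i$ we decompose a Weil module under the scalars of a single block, which need not be induced on the whole space by elements of $G$ (Section 5). As in \cite{Ke}, what remains is an eigenspace count for linear elements. No computer is needed for it. The classification of finite simple groups enters through Theorem \ref{base} and, for nonsolvable $G$, through the structure of coprime automorphisms of simple groups.

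Section 2 contains preliminaries. In Section 3 we derive Theorem A from Theorems D and E, and Theorem E is proved in Section 4. Sections 5 and 6 concern Weil characters, and Sections 7 and 8 treat a nonabelian factor of a tower. The proofs are completed in Section 9. Examples and open questions follow in Sections 10 and 11.

\section{Notation and auxiliary results}

Except in Corollary B, groups are finite. They act on the right, and $B_x$ is the stabilizer of $x$ in $B$. A linear group is \emph{semiregular} if its nonidentity elements fix no nonzero vector. Modules in characteristic prime to the group order are described by their Brauer characters. We have $\ell(Y)<\ell(X)$ for $Y<X$, and $\ell(X)=\ell(N)+\ell(X/N)$ for $N\unlhd X$ \cite{CST}.

We use the standard facts on coprime action without comment: fixed points lift from quotients, an invariant orbit contains a fixed point (Glauberman's lemma \cite[13.8]{Is}), and a coprime automorphism of a solvable group is trivial if it centralizes the Fitting subgroup. If $B$ acts coprimely on an abelian group $M$, then $M$ and $\Irr(M)$ are isomorphic $B$-sets, since every subgroup of $B$ has equally many fixed points on both. If $B$ permutes the summands of a direct decomposition of a module $W$ with $C_W(B)=0$, then the stabilizer of a summand fixes no nonzero vector in that summand.

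\begin{theorem}[{Halasi and Podoski \cite[Theorem 1.1]{HP}}]\label{base}
If $X$ acts faithfully and coprimely on a finite vector space $Y$, then $X$ has a regular orbit on $Y\oplus Y$. In particular, $|X|\le|Y|^2$.
\end{theorem}

\begin{lemma}\label{move}
Let $B$ act coprimely on a solvable group $M$, and let $\lambda$ be a linear character of $M$.
\begin{enumerate}[\rm (a)]
\item Let $x$ be a point of an $MB$-set with $M_x\le\ker\lambda$, and let $B^*$ be the stabilizer in $B$ of the orbit $xM$. Then $B_{xm}=B^*_\lambda$ for some $m\in M$.
\item Let $V$ be an $MB$-module on which $M$ is diagonalizable, and let $v\in V$ have a nonzero component $v_\lambda$ of weight $\lambda$. Then there is $m\in M$ such that $B_{vm}$ fixes $\lambda$ and $v_\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may assume that $B^*$ fixes $x$. Then $B^*$ acts on the abelian group $\bar M=M/M_xM'$, and $\lambda\in\Irr(\bar M)$. So some $\bar m\in\bar M$ has stabilizer $B^*_\lambda$ in $B^*$, and we can choose its preimage $m$ in $C_M(B^*_\lambda)$. Then $B^*_\lambda$ fixes $xm$. Conversely, $B_{xm}$ lies in $B^*$ and fixes $\bar m$.

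(b) Apply (a) to $v$, and note that the $\lambda$-component of $vm$ is a nonzero multiple of $v_\lambda$.
\end{proof}

We say that a nilpotent group $F$ has \emph{extraspecial type} if $Z(F)$ is cyclic and $F/Z(F)$ is abelian of squarefree exponent. Then the Sylow subgroups of $F/Z(F)$ are symplectic spaces, $|F:Z(F)|=d^2$ for an integer $d$, the \emph{degree} of $F$, and every prime divisor of $d$ divides $|Z(F)|$. By P.~Hall's theorem \cite[III, 13.10]{Hu}, a nilpotent group has extraspecial type if its characteristic abelian subgroups are cyclic and central.

Throughout, $q$ is a prime and symplectic spaces are nondegenerate. A subspace $U$ is \emph{coisotropic} if $U^\perp\le U$.

\begin{lemma}\label{symp}
Let $E$ be a symplectic space over $\F_q$, and let $U\le E$ be coisotropic.
\begin{enumerate}[\rm (a)]
\item The orthogonal projection of $U$ to a nondegenerate subspace $E'$ is coisotropic in $E'$.
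\item If a $q'$-group $X$ of isometries normalizes $U$, then $[U,X]$ is coisotropic in $[E,X]$. In particular, if $X$ centralizes $U$, then it centralizes $E$.
\item Let a cyclic group of order $n>2$ act semiregularly on a self-dual $\F_q$-module $Y\ne0$. Then $n$ divides $t_0\pm1$ for a power $t_0>1$ of $q$ with $t_0^2\le|Y|$.
\item Let $F\le\GL(E)$ be a $q'$-group of extraspecial type and degree $d$ with semiregular centre. Then $E$ is a direct sum of $d$ isomorphic modules for $C_{\GL(E)}(F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), the subspace of $E'$ orthogonal to the projection is $U^\perp\cap E'\le U\cap E'$. Part (b) is the case $E'=[E,X]$. In (c), let $Y_0$ be an irreducible submodule, of order $q^e$, so that $q$ has order $e$ modulo $n$. If $Y_0$ is self-dual, then $e$ is even and $n\mid q^{e/2}+1$. Otherwise $Y$ contains $Y_0\oplus Y_0^*$, and we take $t_0=q^e$. In (d), all absolutely irreducible constituents of $F$ have degree $d$, so the algebra spanned by $F$ is a product of rings of $d\times d$ matrices over fields. Its matrix units give the decomposition.
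\end{proof}

\begin{lemma}\label{maximal}
Let $N$ act coprimely on an $\F_q$-space $Y$. Suppose that the stabilizers of the nonzero vectors are maximal subgroups of $N$ and are not all equal. Then $Y$ is irreducible and not self-dual.
\end{lemma}

\begin{proof}
We may assume that $N$ is faithful. If $Y=Y_1\oplus Y_2$ were a proper decomposition, then $N_{y_1+y_2}=N_{y_1}\cap N_{y_2}$ would force all the stabilizers to be equal. So $Y$ is irreducible, and the $N_y$ with $y\ne0$ are core-free. They are nontrivial, since $|N|$ is not a prime, and hence self-normalizing. An involution would negate some $y\ne0$ and so normalize $N_y$ without lying in it. Thus $|N|$ is odd, and $N$ is solvable.

Let $R$ be a minimal normal subgroup of $N$. Then $N=RN_y$ and $R\cap N_y=1$ for all $y\ne0$. So $R$ is semiregular of prime order $p$, and $N$ is a Frobenius group of order $pe$ with $e\ge3$. The fixed spaces of the $p$ complements partition $Y$, and each has order $u$, where $|Y|=u^e$ \cite[15.16]{Is}. Hence $p=(u^e-1)/(u-1)>|Y|^{1/2}+1$, and Lemma \ref{symp}(c) shows that $Y$ is not self-dual.
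\end{proof}

A $q'$-group $X$ acting on a symplectic $\F_q$-space $E$ has a \emph{Weil character} $\omega_E$; see \cite{Is73}. We recall its construction. Let $R$ be a $q$-group of extraspecial type with $R/Z(R)=E$. After enlarging $Z(R)$ if necessary, every isometry of $E$ lifts to an automorphism of $R$ centralizing $Z(R)$, and $q'$-groups of isometries lift uniquely up to conjugacy under $R$. A faithful irreducible $R$-module $\Omega$ has a unique extension to $RX$ with determinant $1$ on $X$, and $\omega_E$ is the character of $X$ on this \emph{Weil module}. The following properties are standard.
\begin{enumerate}[\rm (W1)]
\item $\omega_E$ is integer valued, contains $C_X(E)$ in its kernel, and satisfies $\omega_E(x)^2=|C_E(x)|$.
\item $\omega_E$ is compatible with restriction to subgroups, and $\omega_{E\perp E'}=\omega_E\omega_{E'}$.
\item Over an algebraically closed field of characteristic prime to $q|X|$, an $RX$-module on which $Z(R)$ acts by a faithful linear character has the form $\Omega\otimes W_0$, where $R$ is trivial on $W_0$.
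\end{enumerate}

Finally, let $B$ normalize $R$, and let $w\ne0$ be a vector in an $RB$-module which is semisimple for $R$. We call $w$ \emph{$R$-homogeneous} if it lies in a homogeneous component for $R$. If $\theta$ is the corresponding irreducible module, we put
\[ B(w)=\{b\in B\mid[R,b]\le\ker\theta\}. \]
This is a subgroup of $B$ which is normalized by $B_w$.

\section{The reduction of Theorem A}

Let $A$ act coprimely on $G$. Following Turull \cite{Tu84}, who built on the Fitting chains of Dade \cite{Da}, we call a sequence $(R_1,\dots,R_h)$ of $A$-invariant $p_i$-subgroups of $G$ an \emph{$A$-tower} of height $h$ if $p_i\ne p_{i+1}$, if $R_i$ normalizes $R_j$ for $i<j$, and if the \emph{factors}
\[ P_h=R_h,\qquad P_i=R_i/C_{R_i}(P_{i+1})\quad(i<h) \]
are nontrivial. For solvable $G$, the largest height of an $A$-tower is $h(G)$ \cite[Lemma 1.9]{Tu84}. We put $G_i=R_i\cdots R_1$ and $G_0=1$.

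We call the tower \emph{reduced} if $P_1$ is an irreducible $A$-module and if, for $i\ge2$, we have $[P_i,R_{i-1}]=P_i$ and $[\Phi(P_i),R_{i-1}]=1$. Then $\Phi(P_i)=P_i'$, and by the three subgroups lemma this group is central in $P_i$, hence elementary abelian. The next lemma is essentially in \cite{Tu84}.

\begin{lemma}\label{tower}
If $G$ is solvable, then it has a reduced $A$-tower of height $h(G)$.
\end{lemma}

\begin{proof}
Choose a tower of this height with $\sum|R_i|$ minimal. Clearly $P_1$ is irreducible. Let $i\ge2$, and assume the conditions for smaller indices. Let $P^*\le P_i$ be $G_{i-1}A$-invariant and not centralized by $R_{i-1}$, and replace $R_i$ by the preimage of $P^*$. Then $P_{i-1}$ is replaced by a nontrivial quotient. As $[P_j,R_{j-1}]=P_j$ for $2\le j<i$, the same holds for all earlier factors. So we still have a tower, and $P^*=P_i$ by minimality. Now consider the subgroups $[P_i,R_{i-1}]$ and $\Phi(P_i)$.
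\end{proof}

Step 1 of the next proof follows the strategy of \cite{HI}.

\begin{proposition}\label{reduction}
Theorems D and E imply Theorem A.
\end{proposition}

\begin{proof}
Put $a=|A|$, $\ell=\ell(A)$, $m=|C_G(A)|$ and $e=(2a)^{\ell+2}$. We may assume that $A\ne1$. In Steps 1 to 3 let $G$ be solvable.

\textbf{Step 1.} There is an $A$-invariant $N\unlhd G$ with $|G:N|\le m^{9e/4}$ such that, in every reduced tower in $N$, the group $A$ has no nontrivial fixed point on $P_i/\Phi(P_i)$ for $i\ge2$.

Fix a $GA$-chief series of $G$, and let $N$ be the common centralizer in $G$ of its factors $V$ with $C_V(A)\ne1$. By Theorem E, the product of the orders of these factors is at most $m^e$. The P\'alfy--Wolf theorem \cite[Theorem 3.5]{MW} gives $|G:C_G(V)|\le|V|^{9/4}$, so $|G:N|\le m^{9e/4}$. Given a reduced tower in $N$, intersect the series with $G_i$. Every resulting factor is central in $G_i$ or has no nontrivial $A$-fixed point. For $i\ge2$, no $G_iA$-composition factor of $P_i/\Phi(P_i)$ is centralized by $R_{i-1}$. The claim follows from the Jordan--H\"older theorem.

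\textbf{Step 2.} Put $F=F_\ell(N)$. Then $N/F$ is nilpotent, and $A$ centralizes each of its $A$-invariant abelian subgroups.

Theorem D gives $h(N)\le\ell+1$. If the second claim fails, there is a nontrivial $A$-invariant subgroup $L/F$ without nontrivial fixed points. As $L$ is subnormal in $N$ and $L\not\le F$, we have $h(L)=\ell+1$. Take a reduced tower of this height in $L$.

Suppose that $R_1\cap F$ maps onto $P_1$. Since $[R_i,R_{i-1}\cap F]\le R_i\cap F$, each $R_i\cap F$ then maps onto $P_i$. This gives a tower of height $\ell+1$ in $F$, which is impossible. So $R_1\cap F$ has trivial image in $P_1$, and $P_1$ is a section of $L/F$. Hence $f=\ell+1$, contrary to Theorem D.

\textbf{Step 3.} $|N:F|\le m^{2a+1}$.

Let $R$ be a Sylow $q$-subgroup of $N/F$, let $|C_R(A)|=q^k$, and suppose that $R_0=[R,A]\ne1$. Since $A$ centralizes the characteristic abelian subgroups of $R_0$, this group is special with $Z(R_0)=C_{R_0}(A)$ \cite[24.7]{As}. Let $E=R_0/Z(R_0)$. For $x\in E$, the conditions $[x,x^b]=1$ for all $b\in A$ amount to at most $ak$ homogeneous quadratic equations over $\F_q$. The $A$-orbit of a nonzero solution would generate, with $Z(R_0)$, an abelian subgroup excluded by Step 2. So $\dim E\le2ak$ by the Chevalley--Warning theorem, and $|R|\le q^{(2a+1)k}$.

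Thus for solvable $G$ we have $|G:F_\ell(G)|\le m^{9e/4+2a+1}\le m^{3e}$.

\textbf{Step 4.} The general case.

Numbers of fixed points are multiplicative along $A$-invariant normal series, and $9a\le3e$. So it suffices to show that $|G|\le m^{9a}$ when the solvable radical of $G$ is trivial.

Let $B$ be a coprime group of automorphisms of a nonabelian simple group $S$. If $B\ne1$, then $S$ is of Lie type, say in characteristic $r$, and $B$ is conjugate to a group of field automorphisms \cite[2.5.12, 4.9.1]{GLS}. Hence $|S|<|S|_r^3\le|C_S(B)|^{3|B|}$. It follows that the product $n_0$ of the orders of the nonabelian composition factors of $G$ is at most $m^{3a}$.

Write $\alpha(X)$ for the product of the orders of the abelian composition factors of $X$. By induction and the Frattini argument, $X$ has a solvable subgroup of order at least $\alpha(X)$. So $\alpha(X)\le3^k$ for a permutation group of degree $k$, by \cite{Di}. If $S_1\times\dots\times S_k$ is the socle of $G$, then $\alpha(G)\le3^k\prod|\Out(S_i)|\le\prod|S_i|^2\le n_0^2$. Therefore $|G|\le n_0^3\le m^{9a}$.
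\end{proof}

\section{Modules with fixed points}

Here we prove Theorem E. Call a character $\psi$ of $B$ \emph{basic} if there is a finite coprime $B$-module $Y$, irreducible or the sum of an irreducible module and its dual, with $C_B(Y)\le\ker\psi$ and $|\psi(b)|^2=|C_Y(b)|$ for all $b\in B$. Weil characters and permutation characters of coprime modules are products of basic characters. Factorizations like the following go back to \cite{HI} and \cite{HT}.

\begin{lemma}\label{factor}
Let $B$ act coprimely on a solvable group $G$. Let $\Theta$ be a $GB$-module, irreducible for $G$, over an algebraically closed field of characteristic prime to $|B|$. Then the character of $B$ on $\Theta$ is a product of a linear character and basic characters.
\end{lemma}

\begin{proof}
We use induction on $\dim\Theta$, which divides $|G|$. We may assume that $G$ is faithful and that $\dim\Theta>1$.

Suppose that $G$ has a nonscalar abelian normal $B$-invariant subgroup. One of its weight spaces $\Theta_0$ is $B$-invariant; let $T$ be the stabilizer of $\Theta_0$ in $G$. The trace of $b\in B$ on $\Theta$ is its trace on $\Theta_0$ times $|C_G(b):C_T(b)|$. If $(N_i)$ is a descending $GB$-chief series of $G$, this index is the product of the numbers of fixed points of $b$ on the modules $N_i/(T\cap N_i)N_{i+1}$. Now apply induction to $\Theta_0$.

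Otherwise $F(G)$ has a nonabelian Sylow subgroup $R$ of extraspecial type with scalar centre. Then $\Theta=\Theta_1\otimes\Theta_2$, where $R$ acts irreducibly on $\Theta_1$ and $GB$ acts projectively on both factors. The preimage in $\SL(\Theta_2)$ of the projective image of $G$ is solvable, irreducible and of order prime to $|B|$. The action of $B$ lifts to $\SL(\Theta_2)$ by the Schur--Zassenhaus theorem. Apply induction to $\Theta_2$ and (W3) to $\Theta_1$.
\end{proof}

\begin{proof}[Proof of Theorem E]
Put $a=|A|$. We may replace $V$ by an absolutely irreducible constituent. By Clifford theory and coprimeness, $V$ is induced from a module $\Theta\otimes\beta$ for some subgroup $GB$, where $B\le A$, $\Theta$ is irreducible for $G$, and $\beta$ is an irreducible $B$-module. Let $\psi$ be the character of $B$ on $\Theta$. Then $\dim V\le a\psi(1)$ and $\dim C_V(A)=[\psi\beta,1_B]$.

Write $\psi=\delta\prod\psi_j$, where $\delta$ is linear and $\psi_j$ is basic with module $Y_j$. Choose $K\unlhd B$ maximal subject to
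\[ \prod_{[Y_j,K]\ne0}\psi_j(1)\le(2a)^{\ell(K)}. \]
Write $\psi=\psi'\psi''$, where $\psi''$ is the product of the $\psi_j$ with $[Y_j,K]=0$.

Suppose that $|\psi''(b)|\ge\psi''(1)/2a$ for some $b\notin K$. The normal closure $K_1$ of $\langle K,b\rangle$ is generated by $K$ and $t\le\ell(K_1)-\ell(K)$ conjugates of $b$. If $[Y_j,K]=0\ne[Y_j,K_1]$, then $Y_j=[Y_j,K_1]$, and so $|Y_j|\le|[Y_j,b]|^t$. The product of the corresponding degrees $\psi_j(1)$ is thus at most $(\psi''(1)/|\psi''(b)|)^t\le(2a)^t$. This contradicts the choice of $K$.

Hence $|\psi''(b)|<\psi''(1)/2a$ outside $K$, and every irreducible character of $B/K$ occurs at least $\psi''(1)/2a$ times in $\psi''$. Since $[\psi\beta,1_B]>0$, some constituent of $\psi'\beta$ is trivial on $K$. Therefore $[\psi\beta,1_B]\ge\psi''(1)/2a\ge\psi(1)/(2a)^{\ell(A)+1}$, as required.
\end{proof}

\section{Field automorphisms}

The two lemmas of this section reduce questions on a Weil character to the elements which stabilize one block and act linearly on it. The scalars $S$ are only required to act on that block.

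\begin{lemma}\label{galois}
Let $E\ne0$ be a symplectic $\F_q$-space, let $1\ne S\le\Sp(E)$ be cyclic and semiregular, and let $T\le\Sp(E)$ be a $q'$-group normalizing $S$. Let $\lambda\in\Irr(S)$ be faithful, and let $\omega_\lambda$ be the character of $X=C_T(S)$ on the $\lambda$-eigenspace of the Weil module. Then $(\omega_E)_T=(\omega_\lambda)^T+\psi_2$ for a character $\psi_2\ne0$.
\end{lemma}

\begin{proof}
The group $T$ permutes the eigenspaces of $S$, and $T_\lambda=X$. If $\psi_2=0$, then $|T:X|$ divides the $q$-power $\omega_E(1)$. So $T=X$, and $S$ acts on the Weil module by scalars, contrary to (W1).
\end{proof}

\begin{lemma}\label{lift}
Let a $q'$-group $B$ act on a symplectic space $E^\dagger$ which is the orthogonal sum of the distinct $B$-conjugates of a subspace $E^\circ$. Put $T=N_B(E^\circ)$, and suppose that $(\omega_{E^\circ})_T=\psi_1+\psi_2$ with $\psi_2\ne0$. Then $\omega_{E^\dagger}$ contains $(\psi_1\psi')^B$ for a character $\psi'\ne0$ of $T$ whose kernel contains $C_T((E^\circ)^\perp)$.
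\end{lemma}

\begin{proof}
The Weil module of $E^\dagger$ is the tensor product of those of the conjugates of $E^\circ$, and $B$ permutes the factors. Decompose the first factor as $\Omega_1\oplus\Omega_2$ according to $\psi_1+\psi_2$, and transport this decomposition to the other factors. The $|B:T|$ conjugates of the $T$-submodule $\Omega_1\otimes\Omega_2\otimes\dots\otimes\Omega_2$ form a direct sum.
\end{proof}

\section{Eigenspaces of linear elements}

\begin{theorem}\label{count}
Let $E\ne0$ be a symplectic $\F_q$-space. Let $F\le\Sp(E)$ be a $q'$-group of extraspecial type whose centre $S\ne1$ is semiregular, and let $T\le\Sp(E)$ normalize $F$ and have order prime to $q|F|$. Suppose that $N=C_T(F)$ is semiregular and that $|N|$ is $1$ or a prime. Then $(\omega_E)_T=\psi_1+\psi_2$, where $\psi_2\ne0$ and $\psi_1$ contains every irreducible character of $T$.
\end{theorem}

\begin{proof}
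Put $\omega=\omega_E$, $X=C_T(S)$, $\bar X=X/N$, $x=|\bar X|$, $n=|N|$ and $s=|S|$. Let $d$ be the degree of $F$. By Lemma \ref{symp}(d), $E$ is a sum of $d$ copies of a self-dual module for the semiregular cyclic group $N\times S$. Let $t^2$ be the order of this module, so that $\omega(1)=t^d$ and $t^2\ge q$. If $ns>2$, then Lemma \ref{symp}(c) gives $t\ge\max(q,ns-1)$, and also $t\ge2s-1$ if $q$ and $s$ are odd.

\textbf{Step 1.} A sufficient condition.

Let $Y=X\times S$ if $s>2$, and let $Y=X=T$ if $s=2$. Put
\[ \Sigma=\sum_{1\ne y\in Y}|\omega(y)|/\omega(1). \]
If $\Sigma<1$, then every irreducible character of $Y$ occurs in $\omega$. For $s>2$ the theorem then follows from Lemma \ref{galois}. For $s=2$ we also get $\omega(1)\ge|T|$, and equality is excluded by coprimeness. So we may take for $\psi_1$ the sum of the irreducible characters of $T$.

If $x=1$, then $Y$ is semiregular and $\Sigma=(|Y|-1)/t^d$. This is less than $1$ unless $d=1$, $s>2$ and $t=|Y|-1$. In that case $[\omega,\omega]_Y=\omega(1)$, so exactly one linear character of $Y$ is missing from $\omega$. It is rational, hence not faithful on $S$, and Lemma \ref{galois} applies again. From now on let $x>1$, so that $d\ge2$.

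\textbf{Step 2.} The basic estimates.

The group $\bar X$ acts faithfully and symplectically on $F/S$, so $x\le d^4$ by Theorem \ref{base}. Let $\eta$ be the product of its Weil characters on the Sylow subgroups of $F/S$. For $1\ne g\in\bar X$ we have $\eta(g)=\varepsilon d/\nu$, where $\varepsilon=\pm1$ and $\nu=\nu(g)=|[F/S,g]|^{1/2}>1$. Let $d-c(g)$ be the largest multiplicity of an eigenvalue of $g$ in $\eta$, and let $c$ be the minimum of the $c(g)$. If $g$ has prime order $p$, then $\nu\equiv\varepsilon\pmod p$. The eigenvalue $1$ and each of the other eigenvalues then have the multiplicities
\[ \frac{d(\nu+(p-1)\varepsilon)}{p\nu}\qquad\text{and}\qquad\frac{d(\nu-\varepsilon)}{p\nu}, \]
and both are at most $2d/(p+1)$. Hence $c(g)\ge d(p-1)/(p+1)$ whenever $p$ divides the order of $g$.

By (W3), $\eta$ is a tensor factor of the character of $X$ on each eigenspace of $S$ in $E\otimes\bar\F_q$. So $|\omega(y)|/\omega(1)\le t^{-c(g)}$ if $y\in X$ has image $g\ne1$. The other nonidentity elements of $Y$ fix no nonzero vector. Their number is $z=(s-1)nx+n-1$ if $s>2$, and $z=n-1$ if $s=2$. Thus
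\begin{equation}\label{e1}
\Sigma\le zt^{-d}+n\sum_{g\ne1}t^{-c(g)}.
\end{equation}
If $ns>2$, then $ns\le t+1$, and we obtain two bounds which decrease as $t$ grows:
\begin{align}
\Sigma&\le xt^{1-d}+\frac{t+1}{s}\sum_{g\ne1}t^{-c(g)},\label{e2}\\
\Sigma&<x(t+1)t^{-c}.\label{e3}
\end{align}

\textbf{Step 3.} The case that $x$ is even.

Here $q$, $s$ and $d$ are odd, and \eqref{e2} gives $\Sigma\le3x(2s-1)^{-\lceil d/3\rceil}$. This is less than $1$ for $d\ge25$, since $x\le d^4$. If $d\ge5$ is squarefree, then $s\ge d$ and $x$ divides $\prod_{r\mid d}(r^2-1)$, the product being over primes $r$. So $\Sigma<3d^2/(2d-1)^2<1$.

This leaves $d=3$, with $\bar X\le Q_8$, and $d=9$, with $x\mid640$. The number of involutions in $\bar X$ is at most $1$ and $91$, respectively, as $\F_3^4$ has $90$ nondegenerate planes. An element $g$ of order $4$ has the multiplicities $(d+\eta(g^2)\pm2\eta(g))/4$ and $(d-\eta(g^2))/4$. These are integers, and $|\eta(g)|\le|\eta(g^2)|\le d/3$ are powers of $3$, so the multiplicities are at most $d/3$. Every $g$ of order greater than $2$ has a power of order $4$ or $5$, and therefore $c(g)\ge2d/3$. If $t\ge7$, then \eqref{e2} bounds $\Sigma$ in the two cases by
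\[ \frac8{49}+\frac83\Bigl(\frac17+\frac6{49}\Bigr)<1\qquad\text{and}\qquad\frac{640}{7^8}+\frac83\Bigl(\frac{91}{7^3}+\frac{640}{7^6}\Bigr)<1. \]
Otherwise $t=5$, $s=3$ and $N\le\langle-1\rangle$. As $C_E(y)\cap C_E(-y)=0$, the preimages of an involution of $\bar X$ contribute at most $5^{-d/3}+5^{-2d/3}$ together. So $\Sigma$ is at most
\[ \frac{33+30+60}{125}<1\qquad\text{and}\qquad\frac{2561}{5^9}+91\Bigl(\frac1{5^3}+\frac1{5^6}\Bigr)+\frac{1280}{5^6}<1. \]

\textbf{Step 4.} The case that $x$ is odd and $d$ is not a power of $2$.

If $d$ has a prime divisor $r\ge5$, then $t\ge4$ and $c\ge d/2$, and \eqref{e3} gives $\Sigma<5x/2^d$. For $d\ge20$ we use $x\le d^4$. For $d<20$ the number $d$ is squarefree, and $x<d^2/8$ suffices.

Otherwise $3\mid d$, so $x$ is prime to $6$ and $c\ge2d/3$. As $t\ge2$, we get $\Sigma<3x/2^{2d/3}$. For $d\ge36$ we use $x\le d^4$. For smaller $d$, the orders of the symplectic groups give $x=1$ for $d\in\{3,6\}$, $x\le5$ for $d\in\{9,12,18\}$, and $x\le455$ for $d\in\{24,27\}$. In all cases $\Sigma<1$.

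\textbf{Step 5.} Bounds for $x$ when $d=2^k$.

Now $q$, $n$ and $x$ are odd. Either $3\nmid x$ and $c\ge2d/3$, or $q\ge5$ and $c\ge d/2$. Split $F/S$ into orthogonally indecomposable $\bar X$-modules. Since $x$ is odd, $\bar X$ acts on a nontrivial summand of dimension $2j$ as a subgroup of $\GU_e(2^f)$ or $\GL_e(2^f)$, where $ef=j$ and $e$ is odd. So it induces a group of order at most $2^j+1$ if $e=1$. The odd parts of the orders of $\GL_3(2)$, $\GU_3(2)$, $\GL_5(2)$ and $\GU_5(2)$ are $21$, $81$, $9765$ and $40095$. Hence:
\begin{itemize}
\item $x=3$ for $d=2$, and $x\in\{3,5,9\}$ for $d=4$;
\item for $d=8$, either $x\le21$ or $x\in\{27,81\}$;
\item $x\le243$ for $d=16$, and $x\le40095$ for $d=32$.
\end{itemize}

\textbf{Step 6.} The case $d=2^k$ and $ns>2$.

By \eqref{e3}, $\Sigma<4x\cdot3^{-\lceil2d/3\rceil}$ if $3\nmid x$, and $\Sigma<6x\cdot5^{-d/2}$ otherwise. This leaves only $(d,x)=(4,9)$ and $(2,3)$, where $t\ge5$. In the first case, \eqref{e2} gives $\Sigma\le9/125+12/25$ for $s\ge4$, and \eqref{e1} gives $\Sigma\le2/625+24/25$ for $s=2$.

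Let $(d,x)=(2,3)$. If $X$ is cyclic, then at most two nonidentity elements of $Y$ fix a nonzero vector, and $\Sigma\le(|Y|-3+2t)/t^2\le5/t\le1$. Equality throughout would need $s=6$, but $3\nmid s$. So let $X$ be noncyclic; then $n\ge3$. If $s\ge4$, then $t\ge11$, and $\Sigma\le9/11$ by \eqref{e2}. Let $s=2$. If $X$ is a Frobenius group, then $7\le n\le(t+1)/2$ and $\Sigma=(n-1)t^{-2}+2nt^{-4/3}<1$. Otherwise $X\cong C_3\times C_3$, and $E$ is the direct sum of the fixed spaces of the three complements of $N$. These have orders $t^{2e_i}$ with $0\le e_i\le1$ and $\sum e_i=2$. So $\Sigma=(2+2\sum t^{e_i})/t^2\le(4t+4)/t^2<1$.

\textbf{Step 7.} The case $d=2^k$, $n=1$ and $s=2$.

Here $\Sigma\le(x-1)t^{-c}$, and $t^c\ge3^{d/3}$. This settles $d\ge16$. For $d\le8$, Step 5 shows that $(x-1)t^{-c}<1$ unless $t^2=q\in\{5,7\}$ and $(d,x)$ is $(4,9)$, $(8,27)$ or $(8,81)$. In these cases $\dim E=d$, and comparison of determinants shows that $X$ has the character $\eta$ on $E$. So the dimensions of the fixed spaces of elements of order $3$ are given by Step 2.

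If $d=4$, four nonidentity elements have $\nu=2$ and no nonzero fixed vector, and four have $\nu=4$ and fix a plane. Thus $\Sigma=(4+4q)/q^2<1$.

If $d=8$, then $X$ lies in a Sylow subgroup $C_3\wr C_3$ of $\Sp_6(2)$. Among its elements of order $3$, there are $6$ with $\nu=2$ and $30$ with $\nu=4$. The other $44$ nonidentity elements have a power of order $3$ with $\nu=8$. For $y\in X$ of these three kinds we have $|\omega(y)|=1$, $|\omega(y)|=q^2$ and $|\omega(y)|\le q$. For the second kind $\omega(y)=+q^2$, because $\omega(y)\equiv q^4\pmod3$, and $\mathrm{Re}\,\chi(y)\ge-\chi(1)/2$ for every $\chi\in\Irr(X)$. Therefore
\[ |X|\,[\omega,\chi]\ge\chi(1)(q^4-6-15q^2-44q)>0. \]
As $\omega(1)>|X|$, we finish as in Step 1.
\end{proof}

\section{Nonabelian factors: structure}

In this section and the next we work in the following setting.

\begin{hypothesis}\label{hyp}
Let $\pi$ be a set of primes with $q\notin\pi$, and let $\Delta$ be a group with a solvable normal Hall $\pi'$-subgroup $J$.
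\begin{enumerate}[\rm (i)]
\item $\Delta$ acts on a $q$-group $P$ in which $\Phi(P)=P'$ is central, and it fixes a linear character $\mu\ne1$ of $\Phi(P)$. We put $Z=\{x\in P\mid[x,P]\le\ker\mu\}$ and regard $\Eh=P/Z$ as a symplectic space with the form $\mu([x,y])$.
\item $Q\le J$ is a normal subgroup of $\Delta$ of prime power order with $C_{\Eh}(Q)=0$, and the group induced by $Q$ on $\Eh$ has a central Frattini subgroup.
\item $W$ is a $P\Delta$-module, over an algebraically closed field of characteristic not in $\pi\cup\{q\}$, on which $\Phi(P)$ acts by $\mu$. The vector $0\ne v\in W$ is an eigenvector of $Z$, and so it is $P$-homogeneous.
\end{enumerate}
\end{hypothesis}

Since $P_v\cap\Phi(P)\le\ker\mu$, the image of $P_v$ in $\Eh$ is totally isotropic. Let $U$ be the subspace orthogonal to it. Then $U$ is coisotropic, and for $g\in J$ the subspace belonging in the same way to any vector of $vgP$ is $Ug$.

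\begin{lemma}\label{pair}
Let $B$ be a $\pi$-subgroup of $\Delta$, let $g\in J$ and $u\in Ug$. Then there is $w\in vgP$ such that $B_wB(w)$ stabilizes the pair $(Ug,u)$.
\end{lemma}

\begin{proof}
The linear character $x\mapsto\mu([x,u])$ of $P$ is trivial on $P_{vg}$. By Lemma \ref{move}(a), there is $w\in vgP$ such that $B_w$ fixes $u$. Clearly $B_w$ normalizes $Ug$, and $B(w)$ centralizes $\Eh$.
\end{proof}

Fix an irreducible $\Delta$-submodule $E$ of $\Eh$. It is totally isotropic or nondegenerate.

\begin{lemma}\label{isotropic}
Let $E$ be totally isotropic, let $u\in E$, and let $B\le\Delta$ be a $\pi$-subgroup with $C_W(B)=0$. Then there is $w\in vP$ with $B_w<B_u$ and $B(w)\le B_u$.
\end{lemma}

\begin{proof}
The preimage $M$ of $E$ in $P$ acts on $W$ as an abelian group. Let $\zeta$ be the weight of $v$ for $Z$. Its extensions to $M$ are permuted regularly by $\Irr(E)$ and transitively by $P$, and $B_\zeta$ fixes one of them. So they form a $B_\zeta$-set isomorphic to $E$, and some extension $\lambda$ satisfies $B_\lambda=B_\zeta\cap B_u$. Some vector in $vP$ has a nonzero $\lambda$-component. By Lemma \ref{move}(b), there is $w\in vP$ such that $B_w\le B_\lambda$ fixes a nonzero vector of weight $\lambda$. As $B_\lambda$ fixes no such vector, $B_w<B_u$. Finally, $B(w)$ centralizes $\Eh$.
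\end{proof}

The other case is the heart of the proof.

\begin{theorem}\label{core}
Let $E$ be nondegenerate. Then there is a $Q$-homogeneous vector $\bar u\in E\otimes\bar\F_q$ with the following property. If $B\le\Delta$ is a $\pi$-subgroup with $C_W(B)=0$, and if $\kappa$ is an integer with
\[ \ell(B_{\bar u})\le\kappa\quad\text{and}\quad\ell(B_{\bar u}B(\bar u))\le\kappa+1, \]
then some $w\in vJP$ satisfies $\ell(B_w)\le\kappa-1$ and $\ell(B_wB(w))\le\kappa$.
\end{theorem}

We now construct $\bar u$. If an elementary abelian $q'$-group $M$ acts on a symplectic space, an \emph{$M$-block} is the sum of all irreducible submodules with a given kernel. The blocks form an orthogonal decomposition, and on each of them $M$ induces a semiregular group whose order is $1$ or a prime.

We define subspaces $E_j$, irreducible under $\Delta_j=N_\Delta(E_j)$, starting with $E_0=E$. Let $\bar\Delta_j$ be the group induced on $E_j$. Call a subgroup of $\bar\Delta_j$ \emph{admissible} if it is abelian and normal, lies in the image of $J\cap\Delta_j$, and centralizes the image of $Q$. If $\bar\Delta_{j-1}$ has a noncyclic admissible subgroup, choose one which is elementary abelian, let $M_j$ be its preimage in $J\cap\Delta_{j-1}$, and let $E_j$ be an $M_j$-block of $E_{j-1}$. By Clifford's theorem, $E_j<E_{j-1}$ is irreducible under $\Delta_j\le\Delta_{j-1}$, and $M_j$ acts nontrivially on it. Also $Q\le\Delta_j$.

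The process stops at some $E_n$, and distinct $\Delta$-conjugates of $E_n$ are orthogonal. From now on bars denote images in $\bar\Delta_n$. Let $S$ be a maximal admissible subgroup of $\bar\Delta_n$; it is cyclic. Let $M_{n+1}$ be its preimage in $J\cap\Delta_n$, and put
\[ E_{n+1}=E_n,\qquad\Delta_{n+1}=C_{\Delta_n}(S),\qquad E_{-1}=\Eh,\qquad\Delta_{-1}=\Delta. \]
Let $U_j$ be the orthogonal projection of $U$ to $E_j$. It is coisotropic in $E_j$.

\begin{lemma}\label{structure}
The following hold.
\begin{enumerate}[\rm (a)]
\item Each $M_j$ stabilizes $E_n$, and $\bar M_j\le S$.
\item The image of $J\cap\Delta_n$ contains a $q'$-group $F\unlhd\bar\Delta_n$ of extraspecial type with $\bar Q\le F$ and $Z(F)=S$. The group $S$ is nontrivial and semiregular.
\item The $\pi$-elements of $C_{\bar\Delta_n}(F)$ are the elements of $O_\pi(\bar\Delta_{n+1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
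(a) For $j\le n$, the group $M_j$ induces a normal subgroup of prime order of $\bar\Delta_j$. Such a subgroup centralizes every nilpotent normal subgroup. So $M_j$ stabilizes $E_{j+1},\dots,E_n$ in turn, and $\bar M_jS$ is admissible.

(b) Let $C$ be the centralizer of $\bar QS$ in the image of $J\cap\Delta_n$. If $L$ is $Z(\bar Q)$ or a characteristic abelian subgroup of $F(C)$, then $LS$ is admissible, so $L\le S$. Hence $F(C)$ and $F=\bar Q\,F(C)$ have extraspecial type and centre $S\ne1$. The rest holds because $E_n$ is faithful and irreducible for $\bar\Delta_n$.

(c) Let $y$ be such a $\pi$-element, and let $\bar J$ be the image of $J\cap\Delta_{n+1}$. Then $y$ centralizes $F(C)$, and hence $C$. Since $[\bar J,y]$ centralizes $\bar Q$, it lies in $C$. So $[\bar J,y]=[\bar J,y,y]=1$. As $\bar J$ is a normal Hall $\pi'$-subgroup of $\bar\Delta_{n+1}$, we get $y\in O_\pi(\bar\Delta_{n+1})$. The converse is clear.
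\end{proof}

Let $d$ be the degree of $F$, and let $L$ be the stabilizer of $U_n$ in $O_\pi(\bar\Delta_{n+1})$.

\begin{lemma}\label{regular}
If $d\ge3$, then $L$ has a regular orbit on the nonzero vectors of $U_n$.
\end{lemma}

\begin{proof}
By Lemma \ref{symp}(d), each irreducible $L$-submodule $Y$ of $E_n$ has multiplicity at least $3$. Since $E_n/U_n$ is dual to a submodule of $U_n$, one of $Y$ and $Y^*$ occurs at least twice in $U_n$. Apply Theorem \ref{base} to these two copies, for each pair $\{Y,Y^*\}$, and add the resulting vectors.
\end{proof}

Choose $0\ne u_0\in U_n$, with $L_{u_0}=1$ if $d\ge3$. Let $\bar u$ be a nonzero component of $u_0$ in an eigenspace of $S$ on $E_n\otimes\bar\F_q$. It is $Q$-homogeneous, because $\bar Q$ has class at most $2$ and $Z(\bar Q)$ acts on this eigenspace by a faithful character.

\section{Nonabelian factors: the proof of Theorem \ref{core}}

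Let $B$ and $\kappa$ be as in Theorem \ref{core}, and suppose that the conclusion fails. Put $B_j=B\cap\Delta_j$. For $-1\le j\le n+1$, a \emph{$j$-pair} is a pair $(U_jg,u)$ with $g\in J\cap\Delta_j$ and $0\ne u\in U_jg$. By its stabilizer we mean its stabilizer in $B_j$. For $j\ge0$, every $j$-pair is the projection of a $(j-1)$-pair. The stabilizer of a $(-1)$-pair clearly fixes its projection to $E_0$. For the other steps we have the following.

\begin{lemma}\label{ascent}
Let $1\le j\le n+1$, and let $\xi$ be a $(j-1)$-pair which projects to a $j$-pair with stabilizer $D$. Then for some $m\in M_j$ the stabilizer of $\xi m$ lies in $D$ and commutes with $M_j$ on $E_j$.
\end{lemma}

\begin{proof}
Let $\lambda$ be a faithful linear character of the cyclic group $M_j/C_{M_j}(E_j)$. This group is semiregular, so $(M_j)_\xi\le\ker\lambda$. By Lemma \ref{move}(a), the stabilizer of some $\xi m$ fixes $\lambda$. It therefore lies in $B_j$ and commutes with $M_j$ on $E_j$. As it fixes the projection of $\xi m$, it fixes that of $\xi$.
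\end{proof}

By Lemmas \ref{pair} and \ref{ascent}, the failure of Theorem \ref{core} has the following consequence.
\begin{itemize}
\item[$(*)$] The stabilizer $D$ of any $j$-pair satisfies $\ell(D)\ge\kappa$. If equality holds for a $(-1)$-pair $(Ug,u)$, then $D$ fixes a vector in $vgP$.
\end{itemize}

\begin{lemma}\label{other}
Let $(U_n,u)$ be an $(n+1)$-pair whose stabilizer $D$ satisfies $\ell(D)=\kappa$, and let $K\le D$ be such that $[U_n,K]$ is totally isotropic. Then $K$ centralizes $E\cap E_n^\perp$, and $D$ fixes a vector in $vgP$ for some $g\in J\cap\Delta_n$ with $\bar g\in S$.
\end{lemma}

\begin{proof}
For $j=n,\dots,0$ we construct a $j$-pair $(U_jg,u_j)$ with stabilizer $D$, where $g\in M_{n+1}\cdots M_{j+1}$, such that $[U_jg,K]$ is totally isotropic and $K$ centralizes $E_j\cap E_n^\perp$. Lifting the $0$-pair to a $(-1)$-pair then proves the lemma, by $(*)$ and Lemma \ref{structure}(a). The $n$-pair is provided by Lemma \ref{ascent} and $(*)$.

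Suppose that the $j$-pair has been constructed, where $j\ge1$. Put $M=M_j$ and $E'=E_{j-1}\cap E_j^\perp$. Let $M_0$ be the normalizer of $U_{j-1}g$ in $M$, and let $T$ be the $M_0$-block of $E_{j-1}$ containing $E_j$. We can lift $u_j$ to a vector in $U_{j-1}g\cap T$. By Lemma \ref{ascent} and $(*)$, an $M$-conjugate $(U',u')$ of the lifted pair has stabilizer $D$, and $D$ commutes with $M$ on $E_j$. Note that $u'\in T$ and $N_M(U')=M_0$.

Let $U''$ be the projection of $U'$ to $E_j$. Then $[U'',K]$ is totally isotropic, hence orthogonal to $U''$ and to $U'$. So $[U'',K]\le U'$, and consequently $U'$ contains the projection of $[U',K]$ to $E'$. If $K$ centralizes $E'$, then $(U',u')$ is the required pair. So assume that it does not. By Lemma \ref{symp}(a),(b), $K$ acts nontrivially on $U'\cap E'$. Thus it moves a vector $z\in U'\cap E'$ which lies in a single $M_0$-block $T'$.

\emph{The case $T'=T$.} The pairs $(U',u'+z)$ and $(U',u')$ have the same projection to $E_j$. By Lemma \ref{ascent} and $(*)$, $D$ fixes an $M$-conjugate of $(U',u'+z)$, and so it stabilizes the $M$-orbit of this pair. For $b\in K$ we get $(U',u'+zb)=(U',u'+z)m$ with $m\in M$. Then $m\in M_0$, and $m$ fixes the nonzero projection of $u'$ to $E_j$. So $m$ is trivial on $T$, and $zb=z$. This is a contradiction.

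\emph{The case $T'\ne T$.} Put $Y=U'\cap T'$ and $R=N_{B_{j-1}}(U')$. The group $R$ permutes the $M_0$-blocks. For $y\in Y-C_Y(D)$, the stabilizer of $(U',u'+y)$ permutes $\{u',y\}$. By $(*)$ it is not a proper subgroup of $D$, so it interchanges $u'$ and $y$. Thus $T$ and $T'$ are conjugate under $R$, and in particular $M_0$ acts nontrivially on $T'$. Moreover, $Y-C_Y(D)$ lies in a single orbit $O$ of $N_R(T')$.

The set $Y-O$ spans a proper $N_R(T')$-submodule $Y_1$ of $Y$. Let $Y_2$ be an invariant complement. If $Y_1\ne0$, take nonzero $y_i\in Y_i$. Then $y_2$ and $y_1+y_2$ lie in $O$ but are not conjugate. So $O=Y-\{0\}$. Now $|O|$ is a $\pi$-number, but it is divisible by the prime $|M_0:C_{M_0}(T')|$, which is not in $\pi$. This contradiction completes the construction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{core}]
Put $K=C_B(E_n)$ and $N=C_{B_n}(F)$, and let $D_0$ be the stabilizer of $u_0$ in $B_{n+1}$. Then $D_0\le B_{\bar u}$ and $N\le B(\bar u)$, so
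\[ \ell(D_0)\le\kappa\quad\text{and}\quad\ell(D_0N)\le\kappa+1. \]
By $(*)$, $D_0$ is the stabilizer of the $(n+1)$-pair $(U_n,u_0)$, and $\ell(D_0)=\kappa$.

Let $E^\circ=[E_n,N]$ if $N\ne K$, and $E^\circ=E_n$ otherwise. This nondegenerate subspace is invariant under $F$ and $B_n$. Let $E^\dagger$ be the orthogonal sum of its $B$-conjugates. By Maschke's theorem, $P/\ker\mu$ has a $B$-invariant extraspecial subgroup with central quotient $E^\dagger$. So by (W3) we can write $W=\Omega\otimes W_0$, where $B$ has the character $\omega_{E^\dagger}$ on $\Omega$ and some character $\gamma$ on $W_0$. We shall show that $[\omega_{E^\dagger}\gamma,1_B]>0$, which contradicts $C_W(B)=0$.

\textbf{Step 1.} The case that $|N:K|$ is $1$ or a prime.

By Lemma \ref{other}, applied to $K\le D_0$, we have $K=C_B(E)\unlhd B$, and $K$ fixes a nonzero vector of $W$. Thus $\gamma$ has a constituent which is a character of $B/K$. The group $F$ is faithful on $E^\circ$, since $S$ is. So $C_{B_n}(E^\circ)\le N$, and $B_n/K$ is faithful on $E^\circ$. Now Theorem \ref{count} applies to $E^\circ$, $F$ and $B_n/K$. If $\psi_1$ contains every irreducible character of $B_n/K$, then so does its product with any nonzero character. By Lemma \ref{lift}, $\omega_{E^\dagger}$ contains every irreducible character of $B/K$, and we are done.

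\textbf{Step 2.} The case $d\ge3$.

By Lemma \ref{structure}(c), the image of $D_0\cap N$ lies in $L_{u_0}=1$. So $D_0\cap N=K$, and $\ell(N/K)=\ell(D_0N)-\ell(D_0)\le1$. Hence Step 1 applies.

From now on let $d\le2$ and $\ell(N/K)\ge2$.

\textbf{Step 3.} We have $N=B_{n+1}$, this group normalizes $U_n$, and $Y=[U_n,N]$ is an $S$-invariant maximal totally isotropic subspace of $E^\circ$. Moreover, $\ell(N_y)=\kappa$ for $0\ne y\in Y$.

Let $0\ne u\in U_n$. We claim that the stabilizer of $(U_n,u)$ in $N$ is the stabilizer of an $(n+1)$-pair. This is clear if $N=B_{n+1}$. Otherwise $d=2$, and $B_{n+1}/N$ has order $3$ and is semiregular on $F/S$. As $F_u\cap S=1$, the group $F_uS$ is abelian. So $F/F_uS$ has a nontrivial linear character, whose stabilizer in $B_{n+1}$ is $N$. By Lemma \ref{move}(a), some $F$-conjugate of $(U_n,u)$ has its stabilizer in $N$. The claim follows because $N$ centralizes $F$.

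Since $\ell(N)\le\kappa+1$, it follows from $(*)$ that every $N_u\ne N$ is maximal in $N$, satisfies $\ell(N_u)=\kappa$, and normalizes $U_n$. By Lemma \ref{symp}(b), such subgroups exist and their intersection is $K$. As $K$ is not maximal in $N$, they are not all equal, so they generate $N$. Hence $N$ normalizes $U_n$, and by Lemma \ref{maximal} the module $Y$ is irreducible and not self-dual. Being coisotropic in $E^\circ$, it is maximal totally isotropic, and $E^\circ\cong Y\oplus Y^*$. So $Y$ is $F$-invariant, and $F$ is abelian by Schur's lemma. Thus $F=S$ and $N=B_{n+1}$.

\textbf{Step 4.} The final contradiction.

Fix $0\ne y\in Y$ and put $D=N_y$. By Lemma \ref{other}, with $D$ in the role of $K$, the group $D$ centralizes $E\cap E_n^\perp$ and fixes some $w\in vgP$, where $\bar g\in S$. Since $Y=Yg$ is orthogonal to $Ug$, it lies in the image of $P_w$. So $w$ is an eigenvector of the preimage of $Y$ in $P$.

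Write $\Omega=\Omega^\circ\otimes\Omega'$, where $\Omega^\circ$ is the Weil module of $E^\circ$. Then $D$ is trivial on $\Omega'$. The weight spaces in $\Omega^\circ$ of the preimage of $Y$ are lines, and $E^\circ/Y\cong Y^*$ permutes them regularly. The group $N\times S$ fixes one of these lines and acts on it by a linear character $\delta$. By coprimeness, any line is obtained from this one by an element which commutes with its stabilizer in $N\times S$. So this stabilizer also acts on it by $\delta$. Two consequences follow.

First, $w$ lies in the tensor product of a $D$-invariant line with $\Omega'\otimes W_0$. Hence $[\delta_D\gamma_D,1_D]>0$.

Second, on $N\times S$ the character $\omega_{E^\circ}$ is $\delta$ times the permutation character of $Y^*$, which equals that of $Y$. The stabilizer of $y$ in $N\times S$ is $D$. Therefore $\omega_\lambda$ contains $(\delta_D)^N$ for every $\lambda\in\Irr(S)$. By Lemmas \ref{galois} and \ref{lift}, $\omega_{E^\dagger}$ contains $(\delta_D)^B$.

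Frobenius reciprocity now gives $[\omega_{E^\dagger}\gamma,1_B]>0$.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem D]
Let $\pi$ be the set of prime divisors of $|A|$. Regard $V_i=\Irr(P_i/\Phi(P_i))$ as an $\F_{p_i}G_{i-1}A$-module, and put $\bar V_i=V_i\otimes\bar\F_{p_i}$. Let $\kappa_i$ be $\ell(A)$ minus the number of $j\le i$ with $C_{V_j}(A)=0$, so that $\kappa_h=\ell(A)-f$. We prove the following by induction on $i$.
\begin{enumerate}[\rm (a)]
\item Every nonzero $v\in\bar V_i$ has a $G_{i-1}$-conjugate $w$ with $\ell(A_w)\le\kappa_i$.
\item If $i\ge2$ and $v$ is $R_{i-1}$-homogeneous, then $w$ can be chosen so that also $\ell(A_wA(w))\le\kappa_{i-1}$.
\end{enumerate}
The theorem follows from (a), since $V_h$ and $R_h/\Phi(R_h)$ are isomorphic $A$-sets.

The case $i=1$ is clear. Assume the statements for some $i<h$. Put $V=\bar V_{i+1}$ and $P=P_i$, so that $C_V(P)=0$, and let $0\ne v\in V$. For a linear character $\mu$ of $\Phi(P)$, let $V_\mu$ be its weight space and $Z_\mu=\{x\in P\mid[x,P]\le\ker\mu\}$. The homogeneous components of $V$ for $P$ are the weight spaces of the groups $Z_\mu$ on the spaces $V_\mu$.

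\textbf{Step 1.} It suffices to consider homogeneous vectors.

Let $v'\in V_\mu$ be a nonzero homogeneous component of $v$. If (a) holds for $v'$, we may conjugate $v$ so that $\ell(A_{v'})\le\kappa_{i+1}$. Apply Lemma \ref{move}(b) to the action of $Z_\mu A_\mu$ on $V_\mu$. After replacing $v$ by a $Z_\mu$-conjugate, the stabilizer of $v_\mu$ in $A_\mu$ lies in $A_{v'}$. A second application, to the action of $\Phi(P)A$ on $V$, gives a conjugate $w$ of $v$ with $A_w\le A_{v'}$.

So let $v\in V_\mu$ be homogeneous.

\textbf{Step 2.} The case $\mu=1$.

Now $v$ has a weight $\theta$ which is a nonzero element of $V_i$. By (a) we may assume that $\ell(A_\theta)\le\kappa_i$. Clearly $A_vA(v)\le A_\theta$. If $C_V(A)=0$, then $A_\theta$ does not fix $v$, and so $A_v<A_\theta$. This gives both statements.

\textbf{Step 3.} The case $\mu\ne1$.

Here $i\ge2$, and Hypothesis \ref{hyp} holds with $\Delta=(G_{i-1}A)_\mu$, $J=\Delta\cap G_{i-1}$, $Q=R_{i-1}$ and $W=V_\mu$. The form identifies $\Eh$ with the $\Delta$-submodule $\Irr(P/Z_\mu)$ of $V_i$. We are free to replace $A$ by a $G_{i-1}$-conjugate, since this changes neither $\Delta$ nor the assertion. We always put $B=A\cap\Delta$. For homogeneous $w\in W$ we have $A_w=B_w$ and $A(w)=B(w)$.

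If $C_V(A)\ne0$, choose $0\ne u\in U$. By (a) we may assume that $\ell(A_u)\le\kappa_i=\kappa_{i+1}$, and Lemma \ref{pair} completes the proof.

So let $C_V(A)=0$, whence $C_W(B)=0$ and $\kappa_{i+1}=\kappa_i-1$. If $E$ is totally isotropic, choose $0\ne u\in E$, arrange that $\ell(A_u)\le\kappa_i$, and apply Lemma \ref{isotropic}. Otherwise let $\bar u$ be as in Theorem \ref{core}; it does not depend on $B$. By (a) and (b) we may assume that $\ell(A_{\bar u})\le\kappa_i$ and $\ell(A_{\bar u}A(\bar u))\le\kappa_{i-1}\le\kappa_i+1$. Now apply Theorem \ref{core} with $\kappa=\kappa_i$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Combine Theorems D and E with Proposition \ref{reduction}.
\end{proof}

\begin{proof}[Proof of Corollary B]
The finite $A$-invariant subgroups $H$ of $G$ form a local system. For each of them, consider the normal subgroups of index at most $|C_G(A)|^c$ which are solvable of Fitting height at most $\ell(A)$. By Theorem A these form a nonempty finite set, and intersection turns these sets into an inverse system. The union of the members of a point of the inverse limit is the required subgroup.
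\end{proof}

\begin{proof}[Proof of Theorem C]
Take a reduced tower of height $h=h(G)$, and put $N_i=R_i\cdots R_h$ and $N_{h+1}=1$. Since $h(N_{i+1})\le h-i$, the sequence $(R_i\cap N_{i+1},R_{i+1},\dots,R_h)$ is not a tower. So $R_i\cap N_{i+1}$ has trivial image in $P_i$. If $A$ has a nontrivial fixed point on $P_i/\Phi(P_i)$, it follows that $C_{N_i}(A)>C_{N_{i+1}}(A)$. Hence $h-f\le\ell(C_G(A))$, and Theorem D gives the result.
\end{proof}

\section{Examples}

(1) For every $A\ne1$ there is a solvable group $H$ of Fitting height $\ell(A)$ on which $A$ acts coprimely with $C_H(A)=1$ \cite{Tu84b}. For $G=H^k$ we still have $C_G(A)=1$, while $|G:F_{\ell(A)-1}(G)|$ tends to infinity with $k$. So $\ell(A)$ is optimal in Theorem A.

(2) Suppose that $|A|$ is prime to the order of a nonabelian simple group $S$, and let $A$ permute the factors of $G=S^{|A|}$ regularly. Then $F(G)=1$ and $|G|=|C_G(A)|^{|A|}$. So for such $A$ the exponent in Theorem A must be at least $|A|$.

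(3) Let $A$ have order $3$ and act diagonally, and nontrivially, on a central product $G$ of $k$ copies of $Q_8$. Then $C_G(A)=Z(G)$ has order $2$. Every subgroup avoiding $C_G(A)$ is abelian and has index at least $2^{k+1}$. Thus fixed points cannot be removed by passing to a subgroup of bounded index.

(4) Theorem D fails without coprimeness, even for cyclic $A$. Write $\SL_2(3)=Q_8\langle y\rangle\le\SL_2(7)$ with $y$ of order $3$, and work inside $(\F_7^2\rtimes\SL_2(3))\wr C_5$. Let $A=\langle(y,\dots,y)\rangle\times C_5$, let $R_1\le\langle y\rangle^5$ consist of the tuples with product $1$, and put $R_2=Q_8^5$ and $R_3=(\F_7^2)^5$. This is a reduced tower with $f=3$, whereas $\ell(A)=2$. The only nontrivial fixed point of $A$ on $R_3R_2R_1$ lies in $\Phi(R_2)$.

\section{Outlook}

We have not determined the best exponent in Theorem A. In view of Example (2), it is natural to ask whether it is bounded by a polynomial in $|A|$. Steps 3 and 4 in the proof of Proposition \ref{reduction} give linear exponents, so a polynomial constant in Theorem E would suffice.

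One may also ask for analogues of Theorems A and C for nilpotent $A$ of arbitrary order; compare \cite{Da} and \cite{GE}. Our arguments do not cover this case. By Example (4), a proof would have to take the fixed points in the Frattini subgroups of a tower into account.

\end{document}
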